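# Universal branched covers of reflection arrangements are CAT(0)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V^\circ$ be the complement of the mirrors of a finite complex reflection group. We prove that the metric completion of the universal cover of $V^\circ$ is CAT(0). This proves a conjecture of Allcock, and hence the conjecture of Charney and Davis that the Moussong metric on the Deligne complex of every Artin group is CAT(0). It also proves the ramification conjecture of Panov and Petrunin for all actions preserving a complex structure. We obtain a classification-free proof that reflection arrangements are $K(\pi,1)$, and extend this to all their restrictions. The proof uses the one-parameter family of flat metrics of Couwenberg, Heckman and Looijenga. We show that, after a suitable isotopy, this family shrinks the unit sphere monotonically to a point.

## 1. Introduction

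Let $M$ be a Riemannian manifold and $\Delta$ a closed subset of codimension two. Write $\operatorname{Ram}(M,\Delta)$ for the metric completion of the universal cover of $M\setminus\Delta$. We consider three conjectures.

* **Charney–Davis** [CD2, Conjecture 3]. The Deligne complex of every Artin group is CAT(0) for the Moussong metric.
* **Allcock** [A, Conjecture 1.4]. If $\Delta\subset\mathbb C^n$ is the union of the mirrors of a finite Coxeter group, then $\operatorname{Ram}(\mathbb C^n,\Delta)$ is CAT(0).
* **Panov–Petrunin** [PP1, Conjecture 1.1]. Let a discrete group act on $\mathbb R^m$ by orientation-preserving isometries, and let $\Delta$ be the union of the codimension-two fixed subspaces. Then $\operatorname{Ram}(\mathbb R^m,\Delta)$ is CAT(0), and the inclusion of the universal cover into it is a homotopy equivalence.

**Previous results.** The first conjecture was known when every irreducible spherical parabolic subgroup has rank at most two [CD2], type $A_3$ [C], or type $B_3$ [GH]. For irreducible reflection groups, the other two were known in complex dimension at most two [CD1, PP1]. Allcock's conjecture was open even for the braid arrangement on four strings. For braid arrangements, Panov and Petrunin recently proved the weaker statement that there are no geodesic loops [PP2].

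Asphericity of reflection arrangements is due to Deligne [D] in the real case. The complex case was completed by Bessis [Be], using the classification of reflection groups. Falk and Randell asked for a uniform proof [FR, Problem 3.14]. For restrictions of reflection arrangements, Amend, Deligne and Röhrle [ADR] left finitely many exceptional cases open. A proof of the $K(\pi,1)$ conjecture for Artin groups, which is a consequence of the Charney–Davis conjecture, was recently announced in [O].

**Results.** A *flat* of an arrangement is an intersection $L$ of some of its hyperplanes. The *restriction* to $L$ consists of the hyperplanes $H\cap L$ with $H\not\supset L$.

**Theorem A.** *Let $\Delta$ be the union of the hyperplanes of one of the following arrangements in a Hermitian space $V$:*

1. *the mirrors of a finite unitary reflection group;*
2. *the hyperplanes $z_i=z_j$ in $\mathbb C^n$, with a metric $\sum\mu_i|dz_i|^2$, $\mu_i>0$;*
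3. *a restriction of one of these.*

*Then $\operatorname{Ram}(V,\Delta)$ is CAT(0) and $V\setminus\Delta$ is aspherical.*

**Corollary B.** *The conjectures of Allcock and of Charney–Davis are true. In particular, every spherical Deligne complex is CAT(1).*

**Corollary C.** *Let $M$ be a complete simply connected Kähler manifold of nonpositive sectional curvature, such as $\mathbb C^n$, a complex ball, or a bounded symmetric domain. Let a discrete group act properly on $M$ by holomorphic isometries, and let $\Delta$ be the union of the mirrors of its complex reflections. Then $\operatorname{Ram}(M,\Delta)$ is CAT(0) and $M\setminus\Delta$ is aspherical. In particular, the Panov–Petrunin conjecture holds for every action preserving a complex structure.*

The conditional results [A, Theorems 1.6–1.8] also become unconditional. These are the $K(\pi,1)$ conjecture for Artin groups, the orbifold asphericity of moduli spaces of amply lattice-polarized K3 surfaces, and the asphericity of the discriminant complements of all unimodal hypersurface singularities.

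We do not treat the Panov–Petrunin conjecture for actions that preserve no complex structure. Also, the actions of Artin groups on Deligne complexes are not proper, so Corollary B does not say that these are CAT(0) groups.

**The method.** Couwenberg, Heckman and Looijenga [CHL] deform the Euclidean metric on $V\setminus\Delta$ through flat cone metrics $h_t$, $0\le t<1$. Let $Y_t$ be the completed universal cover of the unit sphere of $h_t$. By induction on dimension, every $Y_t$ is locally CAT(1).

We construct an isotopy under which the metrics of $Y_t$ *decrease* with $t$ and tend to zero as $t\to1$ (§§4–5). Monotonicity comes from a pointwise inequality (§3). That inequality holds because $h_t$ is superharmonic for the fractional Laplacian $(-\Delta)^{1-t}$ along complex lines.

Two distinct geodesics of length less than $\pi$ with the same ends would persist under such a deformation, but they cannot survive the collapse (§6). This last step is in the spirit of Klingenberg's long homotopy lemma and of Bowditch [Bo]. A continuity argument with a different deformation, varying the masses $\mu_i$, is proposed in [PP2].

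## 2. The Dunkl metrics

### 2.1. Definitions and the main theorem

Let $V$ be a Hermitian space of dimension $n$. Hermitian forms are linear in the first variable. Let $\mathcal H$ be a finite set of linear hyperplanes, with complement $V^\circ$. For $H\in\mathcal H$, let $\phi_H$ be a defining linear form and $\pi_H$ the orthogonal projection onto $H^\perp$. Given weights $\kappa_H>0$, put
$$\Omega=\sum_H\kappa_H\frac{d\phi_H}{\phi_H}\,\pi_H,\qquad \nabla^t=d-t\Omega .$$
Write $\Omega_u$ for the value of $\Omega$ on a tangent vector $u$. Since $\Omega_uv=\Omega_vu$, the connection $\nabla^t$ on $TV^\circ$ is torsion free.

These data form a *Dunkl system* if $\Omega\wedge\Omega=0$, that is, if every $\nabla^t$ is flat. The system is *irreducible* if $\mathcal H\neq\emptyset$ and no proper nonzero subspace is invariant under all $\pi_H$. Every Dunkl system is an orthogonal product of irreducible ones and a space without hyperplanes. We call it *unitary* if, on each irreducible factor, $\nabla^t$ has a nonzero flat Hermitian form for all small $t>0$.

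We use the following results of [CHL], numbered as in its 2003 arXiv version.

* **(C1)** The hyperplanes containing a given flat form a Dunkl system. In an irreducible system, $\sum\kappa_H\pi_H$ is a scalar (Proposition 2.3, Lemma 2.13).
* **(C2)** The mirrors of a finite unitary reflection group, with equal weights, form a unitary Dunkl system (Example 2.5, Theorem 3.8). So does arrangement 2 of Theorem A, with weights $\mu_i+\mu_j$ (§§2.3 and 3.6).
* **(C3)** Suppose the system is irreducible, $n\ge2$, and $\sum\kappa_H\pi_H=1$. For $0<t<1$, every nonzero $\nabla^t$-flat Hermitian form is definite. For $t=1$, every such form is semidefinite, with kernel spanned by the Euler field (Theorem 3.1).
* **(C4)** For a flat $L$, the part of $\Omega$ indexed by the hyperplanes $H\not\supset L$, restricted to $L$, preserves $L$. It is the form of a Dunkl system on the restricted arrangement (Lemma 2.16).

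*Until §7, the system is irreducible and unitary, and the weights are scaled so that $\sum\kappa_H\pi_H=1$.* The Euler field $E_x=x$ then satisfies $\Omega_E=1$ and $\nabla^tE=(1-t)\,\mathrm{id}$.

**Lemma 2.1.** *There is a real-analytic family $h_t$, $0\le t\le1$, of $\nabla^t$-flat Hermitian forms on $V^\circ$ such that $h_0$ is the given inner product and $h_t>0$ for $t<1$. If $n\ge2$, then $\ker h_1=\mathbb CE$. For $0<t<1$, every flat Hermitian form is a multiple of $h_t$, and the monodromy is irreducible and nontrivial.*

*Proof.* For $n=1$, take $h_t=|x|^{-2t}|dx|^2$. Now let $n\ge2$.

Invariance of a Hermitian form at a base point under the monodromy is a finite linear system, with coefficients real-analytic in $t\in\mathbb R$. It has nonzero solutions for small $t>0$. Cramer's rule therefore gives a nonzero analytic solution. After dividing out common zeros, it vanishes nowhere on $[0,1]$.

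The monodromy around $H$ is $1+2\pi i\,t\kappa_H\pi_H+O(t^2)$. So the matrix of $h_0$ commutes with every $\pi_H$ and is a scalar, which we normalize to $1$. Positivity and the description of $\ker h_1$ follow from (C3). Finally, two independent flat forms, or a proper invariant subspace, would give a nonzero degenerate flat form, which (C3) excludes for $0<t<1$. ∎

For $t<1$ define
$$g_t=\operatorname{Re}h_t,\qquad N_t=\frac{h_t(E,E)}{(1-t)^2},\qquad B_t(u,v)=h_t(\Omega_uv,E).$$
Let $\partial_v$ and $\bar\partial_v$ be the holomorphic and antiholomorphic derivatives along a constant vector $v$. Flatness of $h_t$ gives
$$\partial_vN_t=\frac{h_t(v,E)}{1-t},\qquad \partial_v\bar\partial_vN_t=h_t(v,v),\qquad \partial_v\partial_vN_t=-t\,\partial_{\Omega_vv}N_t=-\frac{t}{1-t}B_t(v,v).\tag{2.1}$$
Under $x\mapsto\lambda x$, the matrix of $h_t$ is multiplied by $|\lambda|^{-2t}$ and $N_t$ by $|\lambda|^{2-2t}$.

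The Levi-Civita connection of $g_t$ is $\nabla^t$, and $E/(1-t)$ has covariant derivative $\mathrm{id}$. Hence $(V^\circ,g_t)$ is a Riemannian cone with radius function $\sqrt{N_t}$. Let $X_t$ be the completion of its universal cover. It is the Euclidean cone over $Y_t$, the completed universal cover of $S_t^\circ=\{x\in V^\circ:N_t(x)=1\}$.

**Theorem 2.2.** *For every irreducible unitary Dunkl system and every $t\in[0,1)$, the space $X_t$ is CAT(0). Moreover, $V^\circ$ is aspherical.*

### 2.2. Local structure

Fix $p\in V\setminus\{0\}$. Let $L$ be the intersection of the hyperplanes through $p$, so $L=V$ if there are none. Write $\Omega=\Omega_L+\Omega'$, where $\Omega_L$ is the sum over these hyperplanes, and put $\nabla^t_L=d-t\Omega_L$.

This system splits as $V=L\oplus V_1\oplus\dots\oplus V_m$, with each $V_i$ irreducible. The operator $K=\sum_{H\ni p}\kappa_H\pi_H$ vanishes on $L$ and is a scalar $\kappa_i\in(0,1]$ on $V_i$. In fact $\kappa_i<1$. Otherwise all remaining $\pi_H$ would vanish on $V_i$, and $V_i$ would be a proper invariant subspace.

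The next lemma is a version, with parameters, of the local product statements in [CHL, §2.5] and [BP].

**Lemma 2.3.** *There are a neighbourhood $U$ of $p$ and holomorphic embeddings $F_t:U\to V$, analytic in $t\in[0,1]$, such that*
$$F_t(p)=0,\qquad dF_t(p)=\mathrm{id},\qquad F_t^*\nabla_L^t=\nabla^t .$$
*Each $F_t$ is isotopic to $x\mapsto x-p$ through embeddings preserving every $H\ni p$ and its complement.*

*Proof.* Use the coordinate $\xi=x-p$, with Euler field $\mathcal E$, and put $R=tK=t\Omega_L(\mathcal E)$. For integers $k\ge1$, the operators $k-R$ and $k-\operatorname{ad}R$ have inverses of norm $O(1/k)$, uniformly for complex $t$ near $[0,1]$. Hence the equations
$$\mathcal EG=[R,G]-tG\,\Omega'(\mathcal E),\quad G(0)=1,\qquad\qquad(\mathcal E-R)f=G\xi,\quad f(0)=0,$$
have unique power series solutions, with values in $\operatorname{End}V$ and $V$ respectively. By majorization they converge on a fixed ball and are analytic in $t$.

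Put $\Theta=dG-t\Omega_LG+tG\Omega$. By construction $\Theta(\mathcal E)=0$. Flatness gives $d\Theta-t\Omega_L\wedge\Theta-t\Theta\wedge\Omega=0$. Contracting with $\mathcal E$, we get
$$\mathcal L_{\mathcal E}\Theta-[R,\Theta]+t\,\Theta\,\Omega'(\mathcal E)=0 .$$
The homogeneous components of $\Theta$ have degree at least $1$, where $d\xi$ has degree $1$. A lowest nonzero component, of degree $k$, would be killed by $k-\operatorname{ad}R$. Thus $\Theta=0$, which says that $\nabla^t=G^{-1}\nabla_L^tG$. Taking residues shows that $G$ commutes with $\pi_H$ along $H$.

Since $\nabla^t$ is torsion free, $G\,d\xi$ is $\nabla^t_L$-closed. So $\nabla^t_Lf-G\,d\xi$ is $\nabla_L^t$-closed, and it vanishes on $\mathcal E$. It is therefore killed by $\mathcal L_{\mathcal E}-R$, and it is zero by the same degree argument. Taking residues gives $\pi_Hf=0$ along $H$. (For $t=0$ both residue statements are clear, since $G=1$ and $f=\xi$.)

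Now we use Moser's method. For $\lambda\in[0,1]$ put $G_\lambda(\xi)=G(\lambda\xi)$ and $f_\lambda(\xi)=f(\lambda\xi)/\lambda$, extended analytically to $\lambda=0$. Then $\nabla_L^tf_\lambda=G_\lambda d\xi$. Let $P$ be an invertible multivalued matrix function with $d(Ps)=P\nabla^t_Ls$ for all $s$. Then $Pf_\lambda$ gives local affine coordinates for the connection $G_\lambda^{-1}\nabla^t_LG_\lambda$. This connection is $\nabla^t_L$ for $\lambda=0$ and $\nabla^t$ for $\lambda=1$.

The holomorphic vector field $-G_\lambda^{-1}\partial_\lambda f_\lambda$ vanishes to second order at $0$ and is tangent to every $H\ni p$. Its flow $\Psi_\lambda$ is defined near $0$ for all $\lambda\in[0,1]$. Differentiation shows that $(Pf_\lambda)\circ\Psi_\lambda$ is independent of $\lambda$. Take $F_t=\Psi_1^{-1}$. ∎

Write $F_t=(y,z_1,\dots,z_m)$, with $y\in L$ and $z_i\in V_i$. We call these *normal coordinates*, and let them range over a fixed small product of balls.

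Restricting $h_t$ to slices parallel to $V_i$ shows that $V_i$ is unitary. Let $h^i_\tau$ and $N^i_\tau$ be the objects of §2.1 for $V_i$, with its weights divided by $\kappa_i$. For $0<t\le1$, the group $\pi_1(V_i^\circ)$ acts irreducibly and nontrivially on $V_i$, and trivially on the other summands. Consequently
$$h_t=b_t\oplus\bigoplus_ic_i(t)\,h^i_{t\kappa_i},\tag{2.2}$$
where $b_t$ is a constant Hermitian form on $L$. Both $b_t$ and $c_i(t)$ are analytic on $[0,1]$ and positive for $t<1$.

The same argument applies to any flat form defined near $p$. In particular, if $p$ lies on exactly one hyperplane $H$ and $0<t\le1$, then every positive definite flat form near $p$ has the shape
$$b(dy,dy)+c\,|z|^{-2t\kappa_H}|dz|^2.\tag{2.3}$$

In normal coordinates the Euler field is
$$E=p+(1-t)\Big(y+\sum_i\frac{z_i}{1-t\kappa_i}\Big).\tag{2.4}$$
Indeed, the difference of the two sides is a single-valued parallel field. It is therefore constant, and it vanishes at the origin of the coordinates. It follows that
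$$N_t=b_t\Big(y+\frac p{1-t},\,y+\frac p{1-t}\Big)+\sum_ir_i^2,\qquad r_i^2:=c_i(t)N^i_{t\kappa_i}(z_i).\tag{2.5}$$
By induction on $n$ and homogeneity, $N_t(x)$ extends continuously to $V\times[0,1)$ and is positive for $x\neq0$.

For $t<1$, the functions $r_i$ and $\varrho=\big(b_t(y,y)+\sum r_i^2\big)^{1/2}$ have $g_t$-gradient of length one on $V^\circ$. The sublevel sets of $\varrho$ form a neighbourhood basis of $p$.

## 3. The key inequality

**Proposition 3.1.** *For $0\le t<1$, at every point of $V^\circ$ and for every $v\in V$,*
$$|B_t(v,v)|\le h_t(v,v).$$

For $t=0$ this is the triangle inequality. If the $\phi_H$ have norm one, then $B_0(v,v)=\sum\kappa_H\phi_H(v)^2\,\overline{\phi_H(x)}/\phi_H(x)$, while $|v|^2=\sum\kappa_H|\phi_H(v)|^2$. For $n=1$ it is an equality. So fix $n\ge2$ and $0<t<1$. In this section $h_x$ denotes the form $h_t$ at the point $x$.

Call a two-dimensional subspace $\Pi\subset V$ *generic* if it lies in no hyperplane of $\mathcal H$ and none of its nonzero vectors lies in two. The next lemma is a Hodge–Riemann inequality for a unitary local system on a punctured line. We prove it directly.

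**Lemma 3.2.** *Let $e,e'$ be a basis of a generic plane, with $e\in V^\circ$. For every $w\in V$,*
$$I:=\lim_{R\to\infty}\int_{|\zeta|<R}\Big(h_{e'+\zeta e}(w,w)-|\zeta|^{-2t}h_e(w,w)\Big)\,dA(\zeta)\ \le\ 0 .$$

*Proof.* Write $h_{e'+\zeta e}(a,b)=b^*M(\zeta)a$. Let $\zeta_H$ be the point where the line meets $H$, and put $A(\zeta)=\sum\kappa_H\pi_H/(\zeta-\zeta_H)$. With $\partial=\partial/\partial\zeta$, we have
$$\partial M=-tMA,\qquad\bar\partial M=-tA^*M,\qquad A=\zeta^{-1}+O(\zeta^{-2}).$$
By homogeneity, $|\zeta|^{2t}M$ is a real-analytic function of $1/\zeta$ near infinity, with value $h_e$ there.

Near $\zeta_H$, put $\rho=|\zeta-\zeta_H|$ and $\tau=t\kappa_H\in(0,1)$. By (2.3), there is a holomorphic frame on a full disc about $\zeta_H$ in which $M=\operatorname{diag}(1,\dots,1,\rho^{-2\tau})$. In particular, $M$ is locally integrable.

*Solving $\partial(Ms)=Mw$.* Since $t\notin\mathbb Z$, the regular singular equation $s_0'-tAs_0=w$ has a convergent Laurent solution
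$$s_0=\frac{\zeta w}{1-t}+O(1)$$
near infinity. It satisfies $\partial(Ms_0)=Mw$. Choose a cutoff $\chi$ that equals $1$ near infinity and is supported where $s_0$ is defined. The function $f=Mw-\partial(\chi Ms_0)$ is integrable and has compact support. Put
$$\Gamma=f*\frac1{\pi\bar\zeta},\qquad s=\chi s_0+M^{-1}\Gamma,\qquad \mu=\frac1\pi\int f\,dA .$$
Then $\partial(Ms)=Mw$ as distributions on $\mathbb C$. Near infinity, $\Gamma$ is antiholomorphic and equals $\mu/\bar\zeta+O(|\zeta|^{-2})$.

For large $R$, Stokes' theorem gives
$$\pi\,w^*\mu=\int_{|\zeta|<R}w^*Mw\,dA-\frac12\int_0^{2\pi}w^*Ms_0\,\bar\zeta\,d\theta,\qquad\zeta=Re^{i\theta}.$$
In the last term, the contributions of order $R^{1-2t}$ have angular mean zero. That term therefore equals $\pi R^{2-2t}h_e(w,w)/(1-t)+O(R^{-2t})$. Its main part is the integral of $|\zeta|^{-2t}h_e(w,w)$ over the disc. So the limit exists and
$$I=\pi\,w^*\mu.\tag{3.1}$$

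*The sign.* Put $j=M\bar\partial s=\bar\partial(Ms)+tA^*Ms$. Away from the poles,
$$\partial j=\bar\partial(Mw)+tA^*Mw=0 .$$
Hence
$$\bar\partial(j^*s)=(\bar\partial s)^*M\,\bar\partial s\ge0.\tag{3.2}$$
We integrate this over a large disc from which small discs about the poles have been removed.

Use the diagonal frame near $\zeta_H$. The identity
$$\partial\big(\rho^{-2\tau}(\zeta-\zeta_H)^{k+1}\big)=(k+1-\tau)\rho^{-2\tau}(\zeta-\zeta_H)^k$$
shows that $\partial(Ms)=Mw$ has a holomorphic solution whose last component vanishes at $\zeta_H$. Our $s$ differs from it by $M^{-1}$ times a function antiholomorphic on the full disc. So the first $n-1$ components of $s$ are smooth, while $s_n=O(\rho+\rho^{2\tau})$ and $\bar\partial s_n=O(\rho^{2\tau-1})$. Thus $j^*s=O(1+\rho^{2\tau-1})$, and the small circles contribute nothing in the limit.

Near infinity,
$$j=\bar\partial\Gamma+tA^*\Gamma=-(1-t)\frac\mu{\bar\zeta^2}+O(|\zeta|^{-3}),\qquad s=\frac{\zeta w}{1-t}+O(1+|\zeta|^{2t-1}).$$
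So (3.2) yields
$$0\le\lim_{R\to\infty}\frac1{2i}\oint_{|\zeta|=R}j^*s\,d\zeta=-\pi\,\mu^*w .$$
Since $I$ is real, the right side equals $-I$ by (3.1). ∎

*Proof of Proposition 3.1.* By continuity, we may assume that $v\in V^\circ$ and that $v$ and the given point $x$ span a generic plane. Put
$$u(\omega)=h_{x+\omega v}(v,v).$$
This function is positive, locally integrable and $O(|\omega|^{-2t})$ at infinity. It tends to $+\infty$ at the finitely many points where the line meets a hyperplane, which we call poles.

*Step 1: fractional superharmonicity.* Suppose $a$ is not a pole. Apply Lemma 3.2 with $e=x+av$ and $e'=w=v$, and substitute $\zeta=1/(\omega-a)$. Since $e'+\zeta e=(x+\omega v)/(\omega-a)$, we obtain
$$\mathrm{p.v.}\!\int\frac{u(\omega)-u(a)}{|\omega-a|^{4-2t}}\,dA(\omega)\le0 .$$
That is, $(-\Delta)^{1-t}u(a)\ge0$.

Let $\varphi_k$ be smooth, concave and nondecreasing, equal to the identity on $[0,k]$ and constant on $[k+1,\infty)$. The function $u_k=\varphi_k(u)$ is smooth on $\mathbb C$, and $(-\Delta)^{1-t}u_k\ge0$ everywhere. Away from the poles this follows from concavity. At the poles it holds because $u_k$ attains its maximum there.

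The Riesz representation theorem [L, Ch. I, §6] says that a smooth nonnegative function on $\mathbb C$ that tends to zero at infinity and satisfies this inequality is the Riesz potential of its fractional Laplacian. Thus
$$u_k(\omega)=\int|\omega-a|^{-2t}\,d\nu_k(a)\tag{3.3}$$
for a positive, absolutely continuous measure $\nu_k$.

*Step 2: the Beurling transform.* For a function $\psi$ on $\mathbb C$, put
$$\mathcal B_\varepsilon\psi=-\frac1\pi\int_{|\omega|>\varepsilon}\frac{\psi(\omega)}{\omega^2}\,dA,\qquad \mathcal A_\varepsilon\psi=\frac1{\pi\varepsilon^2}\int_{|\omega|<\varepsilon}\psi\,dA .$$
Let $Q(\omega)$ be either $N_t(x+\omega v)$, with $\varepsilon$ small, or $|\omega-a|^{2-2t}$, with $|a|\ne\varepsilon$. In both cases $Q_\omega=O(|\omega|^{1-2t})$ at infinity. Also $Q_\omega=o(1/\rho)$ at distance $\rho$ from a singular point; in the first case this follows from $|Q_\omega|^2\le uQ$. Stokes' theorem, applied outside and inside the circle $|\omega|=\varepsilon$, gives
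$$\mathcal B_\varepsilon Q_{\omega\bar\omega}=\frac1{2\pi i}\oint_{|\omega|=\varepsilon}\frac{Q_\omega}{\omega^2}\,d\omega=\mathcal A_\varepsilon Q_{\omega\omega}.\tag{3.4}$$

For $Q=|\omega-a|^{2-2t}$ we have $Q_{\omega\bar\omega}=(1-t)^2|\omega-a|^{-2t}$ and $|Q_{\omega\omega}|=t(1-t)|\omega-a|^{-2t}$. So the inequality
$$|\mathcal B_\varepsilon\psi|\le\frac t{1-t}\,\mathcal A_\varepsilon\psi$$
holds for $\psi=|\omega-a|^{-2t}$. By (3.3) and Fubini's theorem it holds for $u_k$. By dominated convergence it holds for $u$.

Finally take $Q=N_t(x+\omega v)$ in (3.4), so that $Q_{\omega\bar\omega}=u$, and let $\varepsilon\to0$. This gives $|\partial_v\partial_vN_t|\le\frac t{1-t}h_t(v,v)$ at $x$. By (2.1), this is the assertion. ∎

## 4. A contracting flow

A dot denotes $\partial/\partial t$. Regard $E$ as a real vector field. On $V^\circ\times[0,1)$ define
$$Z_t=-\frac14\operatorname{grad}_{g_t}\dot N_t-\frac{E}{2(1-t)^2},\qquad \Xi=\frac\partial{\partial t}+Z_t,\qquad \sigma_t=\dot g_t+\mathcal L_{Z_t}g_t .$$
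Thus $\sigma_t$ is the rate of change of the metric along the flow of $\Xi$.

**Lemma 4.1.** *We have $\Xi N=0$ and*
$$\sigma_t=-\frac{g_t-\operatorname{Re}B_t}{1-t}.\tag{4.1}$$
*Consequently $-\frac2{1-t}g_t\le\sigma_t\le0$.*

*Proof.* The Riemannian Hessian of a real function $\psi$ is
$$\operatorname{Hess}\psi(v,v)=2\,\partial_v\bar\partial_v\psi+2\operatorname{Re}\big(\partial_v\partial_v\psi+t\,\partial_{\Omega_vv}\psi\big).$$
Differentiating (2.1) in $t$ gives
$$\partial_v\bar\partial_v\dot N=\dot h(v,v),\qquad \partial_v\partial_v\dot N+t\,\partial_{\Omega_vv}\dot N=-\partial_{\Omega_vv}N=-\frac{B(v,v)}{1-t}.$$
Hence $\operatorname{Hess}\dot N=2\dot g-2\operatorname{Re}B/(1-t)$. Also $\mathcal L_Eg=2(1-t)g$. So $\mathcal L_Zg=-\frac12\operatorname{Hess}\dot N-g/(1-t)$, which gives (4.1). The bounds follow from Proposition 3.1.

Differentiating $EN=2(1-t)N$ gives $E\dot N=2(1-t)\dot N-2N$. Since $\operatorname{grad}N=2E/(1-t)$, we get
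$$ZN=-\frac{E\dot N}{2(1-t)}-\frac N{1-t}=-\dot N .\qquad∎$$

We must show that trajectories do not run into the hyperplanes. The reason is that the tip of a two-dimensional cone cannot be displaced with bounded distortion.

**Lemma 4.2.** *Let $D$ be a smooth vector field on a punctured neighbourhood of the tip of a flat two-dimensional cone of angle $2\pi\beta$, where $0<\beta<1$. If $\mathcal L_Dg$ is bounded, then the radial component of $D$ tends to zero along every ray.*

*Proof.* Develop a sector of angle less than $\pi$ into the plane, with its tip at $0$. Integration along segments gives
$$|\langle D(a)-D(b),a-b\rangle|\le C|a-b|^2$$
for $a,b$ in the sector. Using two linearly independent values of $a$, we see that $D(b)$ stays bounded as $b\to0$. Let $D_0$ be a subsequential limit. Then $|\langle D(a)-D_0,a\rangle|\le C|a|^2$ for all $a$ in the sector.

So along the ray with direction $e^{i\vartheta}$, the radial component has the limit $f(\vartheta)=\langle D_0,e^{i\vartheta}\rangle$. Thus $f$ is defined for all rays and satisfies $f''+f=0$. It has period $2\pi\beta<2\pi$, so $f=0$. ∎

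**Lemma 4.3.** *In normal coordinates, $|\Xi r_i|\le r_i/(1-t)$ on $V^\circ$.*

*Proof.* By continuity we may assume $t>0$. Put $r=r_i$. Applying $\Xi$ to $|\operatorname{grad}r|^2=1$ gives
$$\langle\operatorname{grad}r,\operatorname{grad}(\Xi r)\rangle=\tfrac12\sigma_t(\operatorname{grad}r,\operatorname{grad}r).$$
The right side is at most $1/(1-t)$ in absolute value. The integral curves of $\operatorname{grad}r$ are obtained by scaling $z_i$ by positive numbers. So it suffices to show that $\Xi r\to0$ as $r\to0$ along these curves.

Fix a point of $V^\circ$ in normal coordinates. Let $\Sigma$ be the punctured disc obtained by replacing $z_i$ with $\lambda z_i$, $0<|\lambda|\le1$. By (2.2), $\Sigma$ is totally geodesic for every $t$. Its metric is
$$g_\Sigma=dr^2+\beta^2r^2d\theta^2,\qquad \theta=\arg\lambda,\quad \beta=1-t\kappa_i .$$

Work in the space-time coordinates $(F_t(x),t)$. Let $\Xi'$ be the field tangent to $\Sigma\times(0,1)$ with $\Xi't=1$ and $\Xi'r=\Xi'\theta=0$. Let $D$ be the orthogonal projection of the spatial field $\Xi-\Xi'$ to $T\Sigma$. The normal part does not change the induced metric to first order, since $\Sigma$ is totally geodesic. Therefore
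$$\sigma_t|_{T\Sigma}=2\beta\dot\beta\,r^2d\theta^2+\mathcal L_Dg_\Sigma .$$
By Lemma 4.1, $\mathcal L_Dg_\Sigma$ is bounded. Since $\operatorname{grad}r$ is tangent to $\Sigma$, we have $\Xi r=Dr$. Now apply Lemma 4.2. ∎

**Proposition 4.4.** *Every trajectory of $\Xi$ is defined for all $t\in[0,1)$. Hence the flow gives diffeomorphisms $\Phi_t$ of $V^\circ$ with $\Phi_0=\mathrm{id}$ and $N_t\circ\Phi_t=N_0$.*

*Proof.* Let $\ell(x,t)$ be the infimum of the $g_t$-lengths of paths from $x$ that leave every compact subset of $V^\circ$. By the Hopf–Rinow argument, closed balls about $x$ of smaller radius are compact, and the infimum is attained by a geodesic. The first fact shows that $\ell$ is lower semicontinuous in $(x,t)$. Radial paths show that $\ell\le\sqrt N$, and that $\ell\le r_i$ in normal coordinates.

Let $x(t)$ be a trajectory and put $\ell(t)=\ell(x(t),t)$. Fix $t_0$. Let $c:[0,\ell(t_0))\to V^\circ$ be a unit-speed geodesic from $x(t_0)$ that realizes the infimum.

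Since $\sqrt N$ is 1-Lipschitz, $c$ is bounded in $V$ and accumulates at some $q\in V\setminus V^\circ$. It converges to $q$, because it has finite length and the function $\varrho$ at $q$ (or $\sqrt N$, if $q=0$) is 1-Lipschitz. Let $r$ be the function $r_1$ at $q$, or $\sqrt N$ if $q=0$. For $s$ close to $\ell(t_0)$ we have $r(c(s))\le\ell(t_0)-s$.

Fix such an $s$, and move the compact arc $c|_{[0,s]}$ by the flow for times near $t_0$. Let $\bar\ell(t)$ be the length of the moved arc plus the value of $r$ at its far end. Then $\bar\ell\ge\ell$, with equality at $t_0$. Lemmas 4.1 and 4.3 give
$$|\bar\ell'(t_0)|\le\frac{\ell(t_0)}{1-t_0}.$$

A lower semicontinuous function is $C$-Lipschitz if at every point it is touched from above by a smooth function with slope at most $C$ in absolute value. So, for any $T<1$, the function $\log\ell(t)$ is $\frac1{1-T}$-Lipschitz on the part of the trajectory with $t\le T$. On this part, $\ell$ is bounded below and $N$ is constant. Since $\ell\le r_i$ near the hyperplanes, this part stays in a compact subset of $V^\circ$. The trajectory therefore extends to all of $[0,T]$. ∎

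## 5. The collapse

**Proposition 5.1.** *Let $n\ge2$. There are $C$ and $t_1<1$ such that*
$$|B_t(v,v)|\le C(1-t)\,h_t(v,v)$$
*at every point of $V^\circ$, whenever $t_1\le t<1$ and $h_t(v,E)=0$.*

*Proof.* By homogeneity and compactness, it suffices to work near one point $p\neq0$. Use normal coordinates at $p$ and take $t\ge\frac12$. All constants below are independent of $t$.

At $t=1$, (2.4) reads $E=p$. Since $\ker h_1=\mathbb CE$, we have $c_i(1)>0$ and $\ker b_1=\mathbb Cp$. So the linear form $\alpha_t=b_t(\cdot,p)/(1-t)$ extends analytically to $t=1$. Formula (2.5) becomes
$$N_t=\frac{\alpha_t(p)}{1-t}+2\operatorname{Re}\alpha_t(y)+b_t(y,y)+\sum_ir_i^2.\tag{5.1}$$
Let $\|\cdot\|$ be the norm of the flat form $|dy|^2\oplus\bigoplus h^i_{t\kappa_i}$, which is positive definite also for $t=1$. Then
$$\partial_vN_t=\alpha_t(dy(v))+O\Big(|y|+\sum_ir_i\Big)\|v\| .\tag{5.2}$$

*Step 1: $\alpha_1(p)\neq0$.* By (5.1), $(1-t)N_t$ converges near $p$ to the constant $\alpha_1(p)$ as $t\to1$. Since $V\setminus\{0\}$ is connected, this constant does not depend on $p$.

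Suppose it is zero. Then (5.1) shows that $N_t$ converges locally uniformly on $V\setminus\{0\}$ to a continuous function $N_1$, invariant under scalars. On $V^\circ$ its complex Hessian is $h_1\ge0$. So $N_1$ is plurisubharmonic on $V^\circ$ and, being continuous, across the hyperplanes. It descends to the compact space $\mathbb P(V)$ and is therefore constant. This contradicts $h_1\ne0$.

*Step 2: if $h_t(v,E)=0$, then $\|v\|^2\le Ch_t(v,v)$ near $p$, for $t$ near $1$.* By Step 1, the form $b_t+|\alpha_t|^2$ is uniformly positive definite on $L$ for $t$ near $1$. Hence
$$\|v\|^2\le C\big(h_t(v,v)+|\alpha_t(dy(v))|^2\big).$$
Since $\partial_vN_t=0$, (5.2) lets us absorb the last term into the left side, once the neighbourhood is small enough.

*Step 3: $|\partial_v\partial_vN_t|\le C\|v\|^2$ near $p$, for all $v$.* Put $v_i=dz_i(v)$ and $T(v,v)=(dF_t)^{-1}(\partial_v\partial_vF_t)$. By the chain rule,
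$$\partial_v\partial_vN_t=\sum_ic_i(t)\,\partial_{v_i}\partial_{v_i}N^i_{t\kappa_i}+\partial_{T(v,v)}N_t .$$
The sum is $O(\|v\|^2)$ by (2.1) and Proposition 3.1 for the systems $V_i$, because $t\kappa_i\le\kappa_i<1$. By (5.2), it remains to bound the Hilbert–Schmidt norm $\|T\|$.

The tensor $T$ is holomorphic on $U$ and the metric is flat. So $\|T\|^2$ is plurisubharmonic on $U\cap V^\circ$.

Consider a point lying on exactly one hyperplane $H$, and use linear coordinates of which one is $\phi_H$. By (2.3), the metric there is comparable to $|dx|^2+|\phi_H|^{-2t\kappa_H}|d\phi_H|^2$. The only components of $T$ with unbounded weight are $\phi_H(T(a,a'))$ with $a,a'\in H$, and their weight is $|\phi_H|^{-t\kappa_H}$. These components vanish on $H$, because $F_t$ preserves $H$. So for each $t$, the norm $\|T\|$ is bounded near such a point.

Choose a short vector $e\in V^\circ$. For $x$ near $p$, the discs $\{x+\zeta e:|\zeta|\le1\}$ lie in $U$, and their boundaries lie in a fixed compact subset of $U\cap V^\circ$. On that compact set, $\|T\|$ is bounded uniformly for $t\in[\frac12,1]$. For a dense set of $x$, no point of the disc lies on two hyperplanes. Then $\|T\|^2$ extends to a subharmonic function on the disc, and the maximum principle bounds it at $x$. By continuity the bound holds at all $x\in V^\circ$ near $p$.

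Steps 2 and 3, together with (2.1), prove the proposition. ∎

Let $\gamma_t$ be the restriction of $\Phi_t^*g_t$ to $S_0^\circ$.

**Corollary 5.2.** *Let $n\ge2$. For $0\le t\le s<1$,*
$$\Big(\frac{1-s}{1-t}\Big)^2\gamma_t\le\gamma_s\le\gamma_t,\qquad\text{and}\qquad\gamma_s\le C(1-s)\,\gamma_0 .$$

*Proof.* We have $\dot\gamma_t=\Phi_t^*\sigma_t$ on $S_0^\circ$, so the first statement follows from Lemma 4.1.

The tangent space of $S^\circ_t$ is $\mathbb R\,iE\oplus E^\perp$, where $E^\perp$ is the complex orthogonal complement for $h_t$. Since $B_t(E,v)=h_t(v,E)$, this splitting is orthogonal for $\operatorname{Re}B_t$ as well, and $B_t(iE,iE)<0$. By (4.1) and Proposition 5.1, $\dot\gamma_t\le\big(C-\frac1{1-t}\big)\gamma_t$ for $t\ge t_1$. Integrating gives the second statement. ∎

## 6. Proof of Theorem 2.2

We use induction on $n$. If $n=1$, then $V^\circ=\mathbb C^\times$ and $X_t$ is the cone over $\mathbb R$, so both claims hold. Let $n\ge2$.

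By Corollary 5.2, the lifted flow identifies all the $Y_t$ with one topological space $Y$, carrying a family of bi-Lipschitz equivalent metrics. It likewise identifies the cones $X_t$ with one space $X$. The distance $|x|$ from the apex $o$ does not depend on $t$. Lengths of paths in $X$ satisfy
$$\operatorname{len}_s\le\operatorname{len}_t\le\frac{1-t}{1-s}\operatorname{len}_s\qquad(t\le s).\tag{6.1}$$
Lengths of paths in $Y$ satisfy
$$\operatorname{len}_s\le C\sqrt{1-s}\,\operatorname{len}_0 .\tag{6.2}$$
We will use Berestovskii's theorem: a Euclidean cone is CAT(0) if and only if its link is CAT(1) [BH, II.3.14].

### 6.1. Local curvature

**Lemma 6.1.** *For each $t<1$ there is $\varepsilon_t>0$ such that all closed balls of radius at most $\varepsilon_t$ in $Y_t$ are CAT(1).*

*Proof.* Take $p\ne0$, and for small $\rho$ put $U_\rho=\{\varrho<\rho\}$. By Lemma 2.3, the inclusion of $U_\rho\cap V^\circ$ in $V\setminus\bigcup_{H\ni p}H$ is a homotopy equivalence. It factors through $V^\circ$, so $\pi_1(U_\rho\cap V^\circ)\to\pi_1(V^\circ)$ is injective.

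Hence every component of the preimage of $U_\rho\cap V^\circ$ in the universal cover of $V^\circ$ is simply connected. By (2.2), it is isometric to the regular part of a $\rho$-ball, centred on $L$, in
$$X'=(L,b_t)\times\prod_i\sqrt{c_i(t)}\,X^i_{t\kappa_i}.$$
Here $X^i_{t\kappa_i}$ is the space attached to $V_i$, and "regular part" means the part present before completion. By (2.5), after a translation of $L$ this isometry preserves distance to the apex.

The cone $X'$ is CAT(0) by induction, so its link is CAT(1). Finitely many sets $U_{\rho/2}$ cover the compact set $\{N_t=1\}\subset V$. So there is a uniform radius below which every ball in $Y_t$ is isometric to a ball in one of these links. ∎

Every loop in $Y$ can be uniformly approximated by loops in the universal cover of $S_0^\circ$. By Lemma 6.1, sufficiently close loops are homotopic. Hence $Y$ is simply connected.

### 6.2. Straightening paths

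Fix $t$. Paths are parametrized by $[0,1]$, and local geodesics have constant speed. Define the *defect* of a path $\alpha$ in $X_t$ by
$$\operatorname{def}_t(\alpha)=|\alpha(0)|+|\alpha(1)|-\operatorname{len}_t(\alpha).$$
If the defect is at least $\delta>0$, then $\alpha$ stays in $\{|x|\ge\delta/2\}$, and every initial segment of $\alpha$ has defect at least $\delta$. Both facts hold because $|x|$ is 1-Lipschitz.

Call two paths *$t$-equivalent* if they are homotopic, with fixed ends, through paths whose defects have a positive lower bound.

**Lemma 6.2.** *To every path $\alpha$ of positive defect one can assign a local geodesic $\alpha^\sharp$ with the same ends, so that:*

1. *$\alpha$ is homotopic to $\alpha^\sharp$, with fixed ends, through paths no longer than $\alpha$;*
2. *$t$-equivalent paths have the same $\alpha^\sharp$;*
3. *if $\alpha$ is a local geodesic, then $\alpha^\sharp=\alpha$.*

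*Proof.* Let the defect be at least $\delta$. By Lemma 6.1 we can choose $\varepsilon>0$ so that the closed $10\varepsilon$-balls about points of $\{|x|\ge\delta/2\}$ are CAT(0). They are also complete.

We use two standard facts about a local geodesic $c$ in this region [BH, II.4.3].

* If its ends are moved by distances $d_0,d_1<\varepsilon$, there is a local geodesic $c'$ joining the new ends such that $u\mapsto d(c(u),c'(u))$ is convex and $\operatorname{len}c'\le\operatorname{len}c+d_0+d_1$.
* If a local geodesic $c'$ stays within $2\varepsilon$ of $c$, then $u\mapsto d(c(u),c'(u))$ is convex.

Start with the constant path and move its endpoint along $\alpha$, in steps of length less than $\varepsilon$. This produces a continuous family of local geodesics $c_u$ from $\alpha(0)$ to $\alpha(u)$, with $\operatorname{len}c_u\le\operatorname{len}(\alpha|_{[0,u]})$. Each $c_u$ has defect at least $\delta$, so the same $\varepsilon$ works at every step. Put $\alpha^\sharp=c_1$. Following $c_u$ by $\alpha|_{[u,1]}$ gives the homotopy in (1).

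Now let $\alpha'$ have the same ends as $\alpha$ and lie at uniform distance less than $\varepsilon$ from it. Let $c'_u$ be any continuous family of local geodesics from $\alpha'(0)$ to $\alpha'(u)$, with $c'_0$ constant. Whenever $c_u$ and $c'_u$ are within $2\varepsilon$, convexity shows that they are within $d(\alpha(u),\alpha'(u))<\varepsilon$. By continuity this holds for all $u$, so $c_1=c'_1$.

This shows that $\alpha^\sharp$ is independent of the choices. It proves (2), by subdividing a homotopy. It also proves (3), by taking for $c_u'$ the initial segments of $\alpha$. ∎

### 6.3. The continuity argument

Regard $Y$ as the subset $\{|x|=1\}$ of $X$.

**Lemma 6.3.** *Let $t_0<1$. Any two paths in $X$ of positive $t_0$-defect with the same ends $p,q\in Y$ are $t_0$-equivalent.*

*Proof.* Let the paths be $\alpha$ and $\alpha'$, both of $t_0$-length at most $2-\delta$, where $0<\delta<1$. By (6.1), they have $s$-length at most $2-\delta$ for **every** $s\ge t_0$.

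*They are $s$-equivalent for $s$ close to $1$.* Write $\alpha=(r,a)$ and $\alpha'=(r',a')$ in polar coordinates. Then $r$ and $r'$ take values in $[\delta/2,2]$ and have total variation at most $2-\delta$. The paths $a$ and $a'$ in $Y$ are rectifiable.

Deform $r$ and $r'$ linearly to the constant $1$. The paths in these two homotopies have $s$-length at most
$$2-\delta+2\max(\operatorname{len}_sa,\operatorname{len}_sa').$$
Next, $a$ and $a'$ are homotopic with fixed ends, since $Y$ is simply connected. By Lemma 6.1, we may take the homotopy to pass through paths of bounded $0$-length: replace its paths by inscribed geodesic polygons with a fixed large number of sides. By (6.2), all paths in these three homotopies have $s$-length at most $2-\delta/2$ once $s$ is close to $1$.

*Descent in $s$.* Suppose $\alpha$ and $\alpha'$ are $s$-equivalent, with $s\geq t_0$. By Lemma 6.2, they have the same straightening in $X_s$. They are therefore homotopic through paths of $s$-length at most $2-\delta$. By (6.1), the same homotopy is a $t$-equivalence for every $t\in[t_0,s]$ with
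$$\frac{1-t}{1-s}\le\frac{2-\delta/2}{2-\delta}.$$
The right side exceeds $1$ and does not depend on $s$. Finitely many such steps reach $t_0$. ∎

### 6.4. The CAT(0) inequality

Fix $t<1$, and let $p,q\in Y_t$ be at distance less than $\pi$. Their distance in the length space $X_t$ is less than $2$, so they are joined by paths of positive defect.

By Lemmas 6.2 and 6.3, all these paths have the same straightening $c$, which is no longer than any of them. So $c$ is a geodesic. By Lemma 6.2(3), it is the only local geodesic of positive defect from $p$ to $q$.

The geodesic $c$ depends continuously on $p$ and $q$. Indeed, the nearby local geodesics provided by [BH, II.4.3] still have positive defect, so they are the unique geodesics between their ends.

Radial projection matches these geodesics with the geodesics of $Y_t$ [BH, I.5.10]. Thus points of $Y_t$ at distance less than $\pi$ are joined by unique geodesics, which vary continuously with their ends. A locally CAT(1) space with this property is CAT(1), by Alexandrov's patchwork [BH, II.4.9]. Hence $X_t$ is CAT(0).

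### 6.5. Asphericity

By (6.2), any compact subset of $Y$ lies in a ball of radius less than $\pi/2$ in $Y_t$, for $t$ close to $1$. Since $Y_t$ is CAT(1), this ball is contractible. So $Y$ and $X\setminus\{o\}$ are weakly contractible.

Now use the metric of $X_0$, which projects continuously to $V$. By the proof of Lemma 6.1, every sufficiently small open ball about a point of $X_0\setminus\{o\}$ is a ball centred on $L$ in a model $X'$. Such a ball is contractible. Its regular part is homotopy equivalent to the product of the universal covers of the $V_i^\circ$, which is contractible by induction.

These balls form a basis of the topology. A map that is a weak homotopy equivalence over every member of a basis is a weak homotopy equivalence [M, Theorem 6]. So the inclusion of the universal cover of $V^\circ$ in $X\setminus\{o\}$ is one, and $V^\circ$ is aspherical. This completes the induction and proves Theorem 2.2. ∎

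## 7. Proofs of Theorem A and its corollaries

*Proof of Theorem A.* Both conclusions are preserved by orthogonal products. So Theorem 2.2 with $t=0$ proves them for every unitary Dunkl system. By (C2), this covers cases 1 and 2.

For case 3, we show that the restriction (C4) of a unitary system to a flat $L\ne0$ is unitary. We may assume the ambient system is irreducible and normalized.

Let $p\in L$ lie on no hyperplane of the restriction, and take normal coordinates at $p$. The map $y$ is affine for $\nabla^t$, so
$$\partial_u\partial_vy+t\,\partial_{\Omega_uv}y=0 .$$
For $u,v\in L$ we have $\Omega_uv=\Omega'_uv$, which is holomorphic at $p$. The equation therefore holds on $L$, and $y|_L$ is an affine chart for the restricted connection. By (2.5), the complex Hessian of $N_t|_L$ equals $b_t(dy,dy)$ in this chart. So this Hessian is a globally defined, positive definite flat form on the complement of the restricted arrangement, for every $t<1$. ∎

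*Proof of Corollary B.* Allcock's conjecture is the Coxeter case of Theorem A. Allcock shows that it implies the Charney–Davis conjecture [A, §7]. A spherical Deligne complex is the link of the cone point in the Deligne complex of the corresponding Artin group, so it is CAT(1). ∎

*Proof of Corollary C.* We use the following theorem of Allcock [A, Theorem 1.3]. Let $M$ be a complete connected Riemannian manifold of nonpositive curvature, and let $\Delta$ be locally a finite union of totally geodesic submanifolds of codimension two. Suppose that every $T_xM\setminus T_x\Delta$ is aspherical and every tangent space of $\operatorname{Ram}(M,\Delta)$ is CAT(0). Then $\operatorname{Ram}(M,\Delta)$ is CAT(0) and $M\setminus\Delta$ is aspherical.

In our situation, $T_x\Delta$ is the mirror arrangement of the finite group generated by the reflections fixing $x$. The tangent spaces over $x$ are branched covers of $T_xM$ along $T_x\Delta$ [A, §5]. We check that they are the universal ones.

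The mirrors through $x$ are the images of hyperplanes under the diffeomorphism $\exp_x$. So $\exp_x^{-1}$ maps $M\setminus\Delta$ into $T_xM\setminus T_x\Delta$. On the complement of $\Delta$ in a small ball about $x$, this map is a homotopy equivalence. Hence the local fundamental group injects into $\pi_1(M\setminus\Delta)$, and the tangent spaces over $x$ are copies of $\operatorname{Ram}(T_xM,T_x\Delta)$.

Theorem A now supplies both hypotheses of Allcock's theorem. For $M=\mathbb C^n$, the codimension-two fixed subspaces are exactly the mirrors. The universal cover and its completion are both contractible, so the inclusion is a homotopy equivalence. This is the Panov–Petrunin conjecture for these actions. ∎
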